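\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\tW}{\widetilde W}
\newcommand{\Wa}{W_{\mathrm{aff}}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
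\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\kk}{\mathbf k}
\newcommand{\hT}{\widehat\Theta}

\begin{document}
\title{Euler characteristics of affine Springer fibers in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a closed formula for the Euler characteristic of every elliptic affine Springer fiber of a split semisimple group. It is a count of the shortest factorizations of the monodromy into reflections, weighted by root valuations. More generally, we compute the trace of every element of finite order of the affine Weyl group on the cohomology, and hence the Euler characteristics at all parahoric levels. The proof determines the homogeneity operator on Shalika germs at $q=1$.

As a corollary, the Euler characteristic of the stable part is a limit of the trace of the associated braid in the Hecke algebra. This is a numerical form of the Oblomkov--Shende conjecture in all types.
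\end{abstract}

\maketitle

\section{Introduction}
Orbital integrals on a reductive Lie algebra over a local field count points on affine Springer fibers, and one would like to read the invariants of these varieties off the eigenvalues of the element that defines them. Outside type $A$, no general formula has been available even for the Euler characteristic. In this paper we give one in all types, together with the character of the Springer action.

Let $\kk$ be $\C$, or $\overline{\mathbb F}_p$ with $p$ large compared to the root system, and let $K=\kk((t))$. Let $G$ be simply connected and semisimple of rank $r$ over $\kk$, with maximal torus $T$, coroot lattice $X$, Weyl group $W$ and affine Weyl group $\tW=X\rtimes W$. For $\gamma\in\fg(K)$ regular semisimple, the affine Springer fiber \cite{KL} is
$$\Fl_\gamma=\{g\mathbf I\in G(K)/\mathbf I\ :\ \Ad(g^{-1})\gamma\in\operatorname{Lie}\mathbf I\},$$
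where $\mathbf I$ is an Iwahori subgroup. The group $\tW$ acts on its cohomology \cite{Lu96}.

We begin with what is known. For $GL_n$, Kivinen and Tsai \cite{KT}, building on Waldspurger \cite{Wa}, express the Shalika germs of tame elements and the point counts of their affine Springer fibers through nested Dyck paths. They raise the problem of treating other groups, and expect Rouquier complexes to replace their symmetric functions there. The point counts themselves cannot be combinatorial in general: elliptic and hyperelliptic curves occur, as shown by Bernstein--Kazhdan (appendix to \cite{KL}) and Hales \cite{Ha}. Tsai's algorithm \cite{Ts} reduces them to point counts on further varieties.

The value at $q=1$, that is, the Euler characteristic, can still be combinatorial. It was computed for homogeneous elements of Coxeter type in \cite{LS,Fa,So}. Oblomkov and Yun \cite{OY} studied all homogeneous elliptic elements through Cherednik algebras and computed examples. For arbitrary $\gamma$, Trinh \cite{Tr} proposed a description by braids, modelled on the Oblomkov--Shende conjecture for plane curves that Maulik proved \cite{Ma}. See \cite{BBMY} for the Hodge-theoretic picture in the homogeneous case, and \cite{Yu26} for the perverse filtration.

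\subsection{Main results}
We prove the following.
\begin{enumerate}
\item A positive formula for $\chi(\Fl_\gamma)$ (Theorem \ref{thm:euler}).
\item A formula for the trace on $H^*(\Fl_\gamma)$ of every element of finite order of $\tW$ (Theorem \ref{thm:main}).
\item A formula at $q=1$ for unramified orbital integrals (Theorem \ref{thm:unram}).
\item A comparison with traces of braids (Theorem \ref{thm:braid}) and, for homogeneous $\gamma$, the class of the associated Cherednik module (Corollary \ref{cor:cherednik}).
\end{enumerate}

To state them, conjugate $\gamma$ to $\gamma^\flat\in\ft(\kk((t^{1/m})))$. A generator of the Galois group moves $\gamma^\flat$ by an element $w\in W$, the \emph{monodromy}. The \emph{root valuations} are
$$\nu_\alpha=\val\alpha(\gamma^\flat)\in\mathbb Q.$$
We assume that all $\nu_\alpha\ge0$, since otherwise $\Fl_\gamma$ is empty. We also assume that $\gamma$ is elliptic, meaning $X^w=0$; see Remark \ref{rmk:levi} for the general case. Then $\Fl_\gamma$ is a projective variety. The finite group $A_\gamma\cong T^w$ of components of the centralizer lifts to the centralizer and acts on it.

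\begin{theorem}\label{thm:euler}
We have
\begin{align}
\chi(\Fl_\gamma)&=\frac{|W|}{r!}\sum_{s_{\alpha_1}\cdots s_{\alpha_r}=w}\Bigl[X:\sum_i\Z\alpha_i^\vee\Bigr]\,\nu_{\alpha_1}\cdots\nu_{\alpha_r},\label{eq:total}\\
\chi(\Fl_\gamma/A_\gamma)&=\frac{|W|}{r!}\sum_{s_{\alpha_1}\cdots s_{\alpha_r}=w}\nu_{\alpha_1}\cdots\nu_{\alpha_r},\label{eq:stable}
\end{align}
where the sums run over ordered $r$-tuples of positive roots.
\end{theorem}

Eq.~\eqref{eq:total} is the value at $1\in\tW$ of a character formula. That formula has two ingredients, of which only the first depends on $\gamma$.

\begin{definition}\label{def:psi}
For $w'\in W$ with $j=\operatorname{rank}X^{w'}$, put
$$\Psi_\gamma(w')=\frac1{j!}\sum_{v\in W}\ \sum_{s_{\alpha_1}\cdots s_{\alpha_j}w=vw'v^{-1}}\Bigl[X:(1-w)X+\sum_i\Z\alpha_i^\vee\Bigr]\,\nu_{\alpha_1}\cdots\nu_{\alpha_j}.$$
\end{definition}

\begin{definition}\label{def:pairing}
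Let $u\in\tW$ have finite order and linear part $\bar u$. Let $M\supset T$ be the Levi subgroup whose roots are those vanishing on $X^{\bar u}$. Choose a fixed point $y\in|W|^{-1}X$ of $u$ and put
$$\tau=e^{2\pi iy}\in T,\qquad H=Z_M(\tau),$$
using a fixed system of roots of unity in characteristic $p$. Then $\bar u$ is an elliptic element of $W_H$. For elliptic $w'\in W_M$, put
$$\{u,w'\}=\frac1{|W_M|}\sum_e\frac{\tr(\bar u\mid H^*(\cB_e^H))\,\tr(\tau w'\mid H^*(\cB^M_e))}{|\pi_0Z_H(e)|}.$$
Here $e$ runs over the distinguished nilpotent orbits of $H$, and $\cB_e^H,\cB_e^M$ are the ordinary Springer fibers. The Springer action is normalized to be trivial on $H^0$.
\end{definition}

All traces on cohomology are alternating sums.

\begin{theorem}\label{thm:main}
For every $u\in\tW$ of finite order,
$$\tr(u\mid H^*(\Fl_\gamma))=\sum_{w'\in W_M\ \mathrm{elliptic}}\{u,w'\}\,\Psi_\gamma(w').$$
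\end{theorem}

Averaging over the Weyl group of a parahoric subgroup gives the Euler characteristic of the affine Springer fiber at that level, for example in the affine Grassmannian. The pairing $\{u,w'\}$ has the shape of the elliptic Fourier transform of \cite{ACR}; we do not use this.

The proof has three steps.
\begin{enumerate}
\item The Lefschetz formula turns Euler characteristics of ramified fibers into values at $q=1$ of \emph{unramified} orbital integrals over a ramified extension. This is in the spirit of the trace formula of \cite{NS}.
\item As in \cite{Wa,KT}, unramified orbital integrals are built from induction and from the operator by which $\gamma\mapsto\varpi\gamma$ acts on Shalika germs. In \cite{KT} this operator is $\nabla$ at $t=1$.
\item At $q=1$, the even powers of this operator are exponentials of a sum of reflections. We deduce this from a trace identity for the trigonometric Cherednik algebra.
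\end{enumerate}
The last step was suggested by the description of cup products on Hilbert schemes in \cite{LSo} and by the use of Cherednik algebras in \cite{EG}. Weighted reflection factorizations are studied for their own sake in \cite{CD}.

Our results have limits. We obtain Euler characteristics, not Betti numbers or weight polynomials. We determine the perverse grading only for homogeneous $\gamma$. We do not identify $\{u,w'\}$ with Lusztig's Fourier matrix, so only the numerical part of Trinh's conjecture is proved. Small residue characteristics are excluded.

\begin{remark}\label{rmk:levi}
A non-elliptic $\gamma$ is elliptic modulo the center in a Levi subgroup $M$. The central torus of $M$ acts on the quotient of $\Fl_\gamma$ by its translation lattice. The fixed locus consists of $|W/W_M|$ copies of the same quotient for $M$, so the Euler characteristic is again given by Eq.~\eqref{eq:total}, applied to the derived group of $M$.
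\end{remark}

\subsection{Outline of the paper}
Section \ref{sec:orb} collects what we need about orbital integrals, and Section \ref{sec:comb} introduces the reflection operators. Section \ref{sec:cher} computes the homogeneity operator at $q=1$. Theorem \ref{thm:main} is proved in Section \ref{sec:main}. Section \ref{sec:ex} contains examples. Section \ref{sec:app} proves Eq.~\eqref{eq:stable} and the other applications.

\section{Orbital integrals and germ expansions}\label{sec:orb}
Until the end of Section \ref{sec:unram}, $F=k((\varpi))$ is a local field with $|k|=q$, and $\breve F=\bar k((\varpi))$. The group $G$ is any unramified connected reductive group over $F$, and $p$ is large compared to its root datum.

Fix a maximally split maximal torus $T$, a hyperspecial origin in its apartment, and an alcove at the origin. Let $X=X_*(T)$, and let $\theta$ be the action of Frobenius on $X$. Let $\Wa\subset\tW=X\rtimes W$ be the subgroup generated by the affine reflections.

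Let $\cF$ be the set of elements of finite order in the coset $\tW\theta$. For $u\in\cF$ with linear part $\bar u$, put
$$j(u)=\operatorname{rank}X^{\bar u},\qquad d(u)=\det(1-\bar u\mid X/X^{\bar u}).$$
We call $u$ elliptic if $X^{\bar u}$ is central. The conjugacy classes of unramified maximal tori correspond to the $\tW$-classes in $\cF$ that meet $\Wa\theta$ \cite{De06}. We call this class the \emph{type} of the torus. For each type $u$ we fix an integral element $Y_u$ of the Lie algebra of that torus on which all roots are units.

\subsection{The orbital class function}
For a point $y$ of the building, let $P_y$ be the parahoric subgroup and $\fg_{y,\rho}$ the Moy--Prasad lattices. Put $\bar\fg_y=\fg_{y,0}/\fg_{y,0+}$.

Suppose that $y$ lies in the closed alcove, and let $W_y\subset\Wa$ be its stabilizer. For $u\in W_y\theta$ and $Y\in\bar\fg_y(k)$, let $\widetilde Q_u(Y)$ be the trace of Frobenius, twisted by $u$, on the cohomology of the variety of Borel subalgebras containing $Y$. The restriction of $\widetilde Q_u$ to the nilpotent cone is the Green function $Q_u$.

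Let $\gamma$ be an integral regular element in the Lie algebra of an unramified torus. Let $\Lambda_\gamma$ be the lattice obtained by evaluating the $F$-rational cocharacters of that torus at $\varpi$, and put
$$I_\gamma(f)=\int_{\Lambda_\gamma\backslash G(F)}f(\Ad(g^{-1})\gamma)\,dg.$$

\begin{definition}
The \emph{orbital class function} of $\gamma$ is
$$\Theta_\gamma(u)=I_\gamma(\widetilde Q_u)/\vol(P_y).$$
We also put $\hT_\gamma(u)=d(u)\Theta_\gamma(u)$.
\end{definition}

By the construction of the affine Springer action \cite{Lu96}, these numbers are the values of a $\tW$-invariant function on $\cF$, which is independent of $y$. We take it to be zero on the classes that do not meet $\Wa\theta$.

The affine Springer fiber of $Y_u$ is the discrete set $\tW$, on which Frobenius and the Springer action operate from opposite sides. Hence
\begin{equation}\label{eq:depthzero}
\Theta_{Y_u}=\sum_{v\in W}v\cdot\delta_u,
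\end{equation}
where $\delta_u$ is the characteristic function of the $X$-conjugacy class of $u$, and $v$ acts by conjugation. In particular, every $\Theta_\gamma$ is a unique combination of the $\Theta_{Y_u}$.

A function on $\bar\fg_y(k)$ is \emph{uniform} if it is a combination of Deligne--Lusztig functions. Recall that the Deligne--Lusztig function of a torus $S$ and an element $Y\in\operatorname{Lie}S(k)$ is supported on the elements with semisimple part conjugate to $Y$. There it is given by the Green function of $S$ in the centralizer of $Y$.

We use the following theorem of Springer and Kazhdan; see \cite{Le}. The Fourier transform of $\widetilde Q_u$ is a nonzero multiple of $Q_u$. On the nilpotent cone, the Fourier transform of a uniform function is a combination of Green functions. For $Y$ regular in a torus of type $u$ and $e$ nilpotent,
\begin{equation}\label{eq:KS}
\sum_{Y'\sim Y}\psi(\langle Y',e\rangle)=\epsilon\,q^{N}Q_u(e).
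\end{equation}
Here $N$ is the number of positive roots of $\bar\fg_y$, and $\epsilon$ is $-1$ raised to the difference of the split ranks of the group and the torus.

\begin{definition}
The element $\gamma$ is \emph{uniform} if, for all $y$, the function
$$\mu_{\gamma,y}(Y)=I_\gamma(1_{Y+\fg_{y,0+}})$$
on $\bar\fg_y(k)$ is uniform.
\end{definition}

The $Y_u$ are uniform. If $\gamma$ is uniform and topologically nilpotent, then each $\mu_{\gamma,y}$ is a combination of Green functions. Adding an integral central element to $\gamma$ affects neither uniformity nor $\Theta_\gamma$.

\subsection{Shalika germs}
Let $J$ be the span of the nilpotent orbital integrals. We recall DeBacker's homogeneity theorem.

\begin{theorem}[{\cite[Theorem 2.1.5]{De02}}]\label{thm:deb}
Let $\rho\in\R$, and let $\mu$ be an invariant distribution supported on $\bigcup_y\fg_{y,\rho+}$. There is a unique $\Gamma(\mu)\in J$ that agrees with $\mu$ on every test function invariant under some $\fg_{y,\rho+}$. It is zero if and only if $\mu$ vanishes on all functions on the quotients $\fg_{y,\rho}/\fg_{y,\rho+}$.
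\end{theorem}

We take $\rho<0$ close to $0$ and write $\Gamma(\gamma)=\Gamma(I_\gamma)$. The test functions then span the same space as the functions invariant under an Iwahori subalgebra. This space contains every function on $\bar\fg_y$ whose Fourier transform has nilpotent support. So $\Gamma(\gamma)$ determines $\Theta_\gamma$.

Define $\nabla$ on $J$ by $(\nabla\mu)(f)=\mu(f(\varpi\,\cdot))$. Then $\Gamma(\varpi\gamma)=\nabla\Gamma(\gamma)$. The operator $\nabla^2$ is diagonal in the basis of nilpotent orbits $\mathbb O$, with eigenvalues $q^{\dim\mathbb O}$.

\begin{lemma}\label{lem:germ}
Let $\gamma$ be uniform, and write $\Theta_\gamma=\sum c_u\Theta_{Y_u}$. Then $\Gamma(\gamma)=\sum c_u\Gamma(Y_u)$. For all $a\ge1$ and all $y$,
$$\mu_{\varpi^a\gamma,y}=\sum c_u\,\mu_{\varpi^aY_u,y}.$$
\end{lemma}
\begin{proof}
Put $\mu=I_\gamma-\sum c_uI_{Y_u}$. The function $\mu_y$ is uniform and orthogonal to all $\widetilde Q_u$. On the nilpotent cone, its Fourier transform is therefore a combination of Green functions that is orthogonal to all Green functions. So it vanishes there.

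Let $y'$ be any point. Since $\rho$ is close to $0$, there is a nearby point $y$ with
$$\fg_{y,0+}\subset\fg_{y',0}\subset\fg_{y',\rho+}\subset\fg_{y',\rho}\subset\fg_{y,0}.$$
A function on $\fg_{y',\rho}/\fg_{y',\rho+}$ is thus a function on $\bar\fg_y$ invariant under a parabolic subalgebra. Its Fourier transform has nilpotent support, so $\mu$ kills it. Theorem \ref{thm:deb} gives $\Gamma(\mu)=0$.

Finally, if $f$ is invariant under $\fg_{y,0+}$, then $f(\varpi^a\,\cdot)$ is invariant under $\fg_{y,0}$. So it is killed by $\mu$, which proves the last assertion.
\end{proof}

\subsection{Descent}
Let $L$ be a Levi or twisted Levi subgroup containing the centralizer of $\gamma$. Then $\cF_L$ is identified with a subset of $\cF$. We extend functions on $\cF_L$ by zero and put $\Ind f=\sum_{v\in W/W_L}v\cdot f$. The following two reductions are standard.

\begin{lemma}\label{lem:descent}
\begin{enumerate}
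\item Suppose that $L$ is a Levi subgroup over $F$ and that $\gamma$ is uniform in $L$. Then $\gamma$ is uniform in $G$, and
$$\Theta^G_\gamma=|\det(\operatorname{ad}\gamma\mid\fg/\mathfrak l)|^{-1/2}\Ind\Theta^L_\gamma.$$
\item Suppose that $\gamma=Y+\gamma'$, where $Y\in\fg(k)$ is semisimple with centralizer $L$, and $\gamma'\in\mathfrak l(F)$ is topologically nilpotent and uniform. Then $\gamma$ is uniform, and $\Theta^G_\gamma=\Ind\Theta^L_{\gamma'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By parabolic descent and the Iwasawa decomposition, $\mu_{\gamma,y}$ is the displayed factor times a sum of Harish-Chandra inductions of the functions $\mu^L_{\gamma,y'}$. Harish-Chandra induction preserves uniform functions, and the Mackey formula for $\widetilde Q_u$ gives the identity.

(2) Every point $y'$ with $\gamma\in\fg_{y',0}$ lies in the building of $L$. So $\mu_{\gamma,y}$ is a sum, over the $L(F)$-orbits of such points conjugate to $y$, of the functions obtained by translating $\mu^L_{\gamma',y'}$ by $Y$ and conjugating. This operation takes Green functions to Deligne--Lusztig functions. The identity follows from the character formula, which says that for nilpotent $e$ commuting with $Y$, the class function $u\mapsto\widetilde Q_u(Y+e)$ is induced from $u\mapsto Q^L_u(e)$.
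\end{proof}

\begin{remark}\label{rmk:bounded}
Let $\gamma\in\ft(\breve F)$ be regular. The points $y$ with $\gamma\in\fg_{y,0}$ lie within a bounded distance of the apartment of $T$, and the bound depends only on the root valuations \cite[\S2]{KL}. Suppose that an isometry of the reduced building preserves this apartment and has a single fixed point in it. The isometry commutes with the nearest point projection to the apartment. So those $y$ that it fixes form a bounded set.
\end{remark}

\subsection{Values at $q=1$}
Let $F_n/F$ be the unramified extension of degree $n$. Types are unchanged by passing to $F_n$, provided that $n\equiv1$ modulo a sufficiently divisible $N$.

\begin{definition}
Let $c$ be a quantity defined over each such $F_n$. We write $c\approx c_0$ if there are an $N$ and a rational function $P$, regular at $1$, such that
$$c=P(q^n)\ \text{ for all }n\equiv1\bmod N,\qquad P(1)=c_0.$$
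\end{definition}
This relation respects sums and products, and $q\approx1$.

\section{Reflections and combinatorics}\label{sec:comb}
For a root $\alpha$ and $i\in\Z$, put $s_{\alpha,i}=t^{i\alpha^\vee}s_\alpha\in\Wa$, where $t^\lambda$ denotes translation by $\lambda$.

\begin{definition}
Let $f$ be a function on $\cF$ that is invariant under conjugation by $X$. If $\alpha$ vanishes on $X^{\bar u}$, put $(D_\alpha f)(u)=0$. Otherwise, let $(D_\alpha f)(u)$ be the mean value of the periodic function $i\mapsto f(s_{\alpha,i}u)$. We put $D=\sum_{\alpha>0}D_\alpha$.
\end{definition}

In the second case, the hyperplane of $s_{\alpha,i}$ cuts the fixed space of $u$ transversally. So $s_{\alpha,i}u$ lies in $\cF$, and $j(s_{\alpha,i}u)=j(u)-1$. The operator $D$ is nilpotent and commutes with $W$.

For $w\in W\theta$ and a character $\kappa$ of $X/(1-w)X$, let $\delta_{\kappa,w}$ be the function on $\cF$ that sends $t^\lambda w$ to $\kappa(\lambda)$ and vanishes at elements with any other linear part. These functions span the $X$-invariant functions.

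\begin{lemma}\label{lem:D}
\begin{enumerate}
\item If all $\kappa(\alpha_i^\vee)=1$ and $j(s_{\alpha_1}\cdots s_{\alpha_l}w)=j(w)+l$, then
$$D_{\alpha_1}\cdots D_{\alpha_l}\delta_{\kappa,w}=\delta_{\kappa,s_{\alpha_1}\cdots s_{\alpha_l}w}.$$
Otherwise the left side is zero.
\item $D$ commutes with every $D_\beta$.
\item If $L$ is a Levi subgroup over $F$, then $D^G\Ind=\Ind D^L$.
\item If $\mathrm{pr}$ is the $\bar u$-equivariant projection onto $X_\R^{\bar u}$ and $\mathrm{pr}\,\alpha^\vee\ne0$, then
$$d(s_{\alpha,i}u)=\langle\alpha,\mathrm{pr}\,\alpha^\vee\rangle\,d(u).$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $s_{\alpha,i}t^\lambda w'=t^{i\alpha^\vee+s_\alpha\lambda}s_\alpha w'$. The mean of $\kappa(i\alpha^\vee+s_\alpha\lambda)$ over $i$ is $\kappa(\lambda)$ if $\kappa(\alpha^\vee)=1$, and $0$ otherwise. This proves the case $l=1$. The general case follows because a reflection changes $j$ by at most one.

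(2) Use (1) and the identity $s_\alpha s_\beta=s_\beta s_{s_\beta\alpha}$. If $\kappa(\beta^\vee)=1$, the set of $\alpha$ with $\kappa(\alpha^\vee)=1$ is stable under $s_\beta$.

(3) Let $w\in W_L\theta$ and $j(s_\alpha w)=j(w)+1$. Then $\alpha$ vanishes on $X^w$, so it is a root of $L$. Hence $D^G$ and $D^L$ agree on functions supported on $\cF_L$.

(4) Let $z\to1$ in the identity
$$\det(1-zs_\alpha\bar u)=\det(1-z\bar u)\bigl(1+z\langle\alpha,\bar u(1-z\bar u)^{-1}\alpha^\vee\rangle\bigr).\qedhere$$
\end{proof}

\section{The Cherednik algebra and homogeneity}\label{sec:cher}
The aim of this section is the following theorem.

\begin{theorem}\label{thm:nabla}
For every type $u_0$ and every $a\ge1$, the element $\varpi^aY_{u_0}$ is uniform. If $a$ is even, then
$$\hT_{\varpi^aY_{u_0}}\approx\exp(aD)\,\hT_{Y_{u_0}}.$$
\end{theorem}

By Lemmas \ref{lem:descent}(1) and \ref{lem:D}(3), we may assume that $u_0$ is elliptic. By Lemma \ref{lem:germ}, the choice of $Y_{u_0}$ does not matter. After conjugating over $\breve F$, we may therefore take
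$$\gamma=\varpi^aY,\qquad Y\in\ft(\bar k)\text{ regular},$$
with a Frobenius $\phi$ that acts on the apartment by $u_0$. Let $x$ be its fixed point in the reduced apartment.

The lattice $\Lambda_\gamma$ is central and permutes the components of the affine flag variety freely. We keep one component from each orbit of $\phi$-stable components. This leaves finitely many. Let $Z$ be the affine Springer fiber of $\gamma$ in these components, and $Z_y$ its analogue for $P_y$. There is a residue map from $Z_y$ to the quotient stack of the nilpotent cone of $\bar\fg_y$. The number $\Theta_\gamma(u)$ is the sum of $Q_u$ over the finite set $Z_y^\phi$.

The intersections of $Z$ with the orbits of an Iwahori subgroup $I\subset P_x(\breve F)$ containing $T(\bar k)$ are affine spaces \cite{GKM}.

\subsection{Uniformity}
Let $\cC$ be a simple equivariant perverse sheaf on the nilpotent cone of $\bar\fg_y$ that is not a summand of the Springer sheaf. By the generalized Springer correspondence \cite{Lu84}, all equivariant Ext groups between $\cC$ and the Springer sheaf vanish. Moreover, the trace functions of the Frobenius-stable sheaves of this kind span the orthogonal complement of the Green functions.

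Let $V$ be a $B$-stable subspace of the nilradical of a Borel subalgebra of $\bar\fg_y$. Precup and Sommers \cite{PS} show that the direct image of the constant sheaf from $\bar G_y\times^BV$ is a sum of shifts of summands of the Springer sheaf. Their theorem over $\C$ carries over to large $p$, since only finitely many $V$ occur. By adjunction, the $B$-equivariant compactly supported cohomology of $\cC|_V$ vanishes. Hence
\begin{equation}\label{eq:vanish}
H_c^*(V,\cC)=0.
\end{equation}

\begin{proposition}\label{prop:uniform}
The element $\gamma$ is uniform.
\end{proposition}
\begin{proof}
We must show that the trace function of $\cC$ sums to zero over $Z_y^\phi$. The orbits of $P_x(\breve F)$ are of finite type and are permuted by $\phi$. Each is a finite union of $I$-orbits. So it suffices to show that $\cC$ has no compactly supported cohomology on $Z_y\cap Iv$, for each point $v$ of the apartment conjugate to $y$.

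Let $z$ be a generic point of the alcove of $I$. Let $I^+$ and $T^+$ be the pro-unipotent radicals of $I$ and of its intersection with $T$. The map
$$T^+\backslash I^+\longrightarrow\fg_{z,0+}/\ft_{0+},\qquad g\longmapsto\Ad(g^{-1})Y-Y,$$
is an isomorphism on each graded piece of the Moy--Prasad filtration, hence an isomorphism. The $\ft$-component of $\Ad(g^{-1})\gamma$ lies in $\ft_{0+}$, since $a\ge1$.

In these coordinates, the condition $\Ad(g^{-1})\gamma\in\fg_{v,0}$ therefore defines a linear subspace. The residue map is a linear surjection from it onto the span $V\subset\bar\fg_v$ of the affine root spaces with
$$\tilde\alpha(v)=0,\qquad\tilde\alpha(z)>a.$$
This $V$ is a $B$-stable subspace of a nilradical. Modulo a deep congruence subgroup, the set of these $g$ is a torsor under a connected unipotent group both over the linear subspace and over $Z_y\cap Iv$. So the cohomology in question is a shift of $H_c^*(V,\cC)$, which vanishes by Eq.~\eqref{eq:vanish}.
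\end{proof}

\subsection{A trace identity}
Let $u\in W_y\theta$. Choose a bounded closed subset of $Z_y$ that is cut out by a $\phi$-stable union of $P_x(\breve F)$-orbits. By Remark \ref{rmk:bounded}, we can arrange that it contains the rational points over all the fields $F_n$ in question. Let $Z_c\subset Z$ be its preimage. The Grothendieck--Lefschetz formula gives
$$\Theta_\gamma(u)=\tr(u\mid H^*(Z_c)),$$
where the factor $\theta$ of $u$ acts by Frobenius.

Since $Z_c$ is paved by affine spaces, Frobenius acts on $H^{2i}(Z_c)$ as $q^i\phi_0$, with $\phi_0$ of finite order. Hence
$$\Theta_\gamma(u)\approx\Theta^1(u),$$
where $\Theta^1(u)$ is the same trace with $\phi_0$ in place of Frobenius. Put $\hT^1=d\cdot\Theta^1$.

\begin{proposition}\label{prop:trace}
For all $u\in\cF$,
$$(j(u)-j(u_0))\,\hT^1(u)=a\,(D\hT^1)(u).$$
\end{proposition}
\begin{proof}
\emph{Step 1: the module.} Combining loop rotation with the rational cocharacter $x$ gives an action of $\Gm$ on $Z$ that is compatible with $\phi$. It scales $\gamma$ with $a$ times the weight of loop rotation. We specialize the equivariant parameter of loop rotation to $1$. By localization, the equivariant cohomology becomes
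$$\mathcal M=\bigoplus_CH^*(C),$$
the sum over the connected components $C$ of $Z^{\Gm}$.

The Springer action and the equivariant Chern classes of line bundles act on $\mathcal M$. The latter are indexed by the affine functions $\xi$ on the reduced apartment. They satisfy the relations of the trigonometric Cherednik algebra \cite[\S3.3]{OY}:
\begin{equation}\label{eq:daha}
s_i\xi-s_i(\xi)s_i=a\langle\xi,\alpha_i^\vee\rangle.
\end{equation}
These relations are pulled back along the residue maps from the graded Hecke algebras of the reductive quotients. So they hold for our choice of $\Gm$ and in characteristic $p$. The operator $\phi_0$ normalizes $\Wa$ through $\theta$, and we let $\theta$ act by $\phi_0$.

Each $\xi$ preserves each $H^*(C)$. Let $Z_i$ be the affine Springer fiber for the minimal parahoric of $s_i$. The operator $s_i$ comes from an endomorphism of a sheaf on $Z_i$. So it maps $H^*(C)$ into the sum of those $H^*(C')$ for which $C$ and $C'$ lie over the same component of $Z_i^{\Gm}$.

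\emph{Step 2: components have bounded size.} Let $\bar G_x$ be the reductive group whose roots are the affine roots vanishing at $x$. A component of $Z^{\Gm}$ or of $Z_i^{\Gm}$ lies in a variety
$$\{gv:\ g\in\bar G_x,\ \Ad(g^{-1})Y\in\mathfrak h_v\}.$$
Here $v$ is a point of the apartment, and $\mathfrak h_v$ is spanned by $\ft$ and the root spaces of $\bar G_x$ with $\tilde\alpha(v)\ge-a$.

Choose positive roots of $\bar G_x$ that are nonnegative at $v$. Then $\mathfrak h_v$ lies in the parabolic subalgebra whose Levi factor is generated by the simple roots with $\tilde\alpha(v)\le a$. The regular semisimple element $Y$ lies in only finitely many conjugates of this subalgebra, and the conjugate is constant along a component. So the $T$-fixed points of a component lie in a single orbit of the Weyl group of such a Levi factor. Their diameter is therefore bounded in terms of $a$. Every component is projective, so it contains a $T$-fixed point.

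\emph{Step 3: the trace.} Let $h$ be a product of operators $s_i$ and $\xi$ and of one factor $\theta$. Suppose that the block of $h$ from $H^*(C)$ to itself is nonzero. By Steps 1 and 2, a $T$-fixed point of $C$ is moved by $u_0$ a distance bounded in terms of the length of $h$. Since $u_0$ is elliptic, this happens for only finitely many $C$. We can therefore define $\Tr(h)$ as the sum of the traces of these blocks.

The same argument shows that $\Tr(h)$ is a finite sum over closed chains of components, one for each factor of $h$. So $\Tr$ is invariant under cyclic permutation of the factors.

For $u\in W_y\theta$ and $Z_c$ large we have $\Tr(u)=\Theta^1(u)$. Indeed, $H^*_{\Gm}(Z_c)$ is free over the ring of the equivariant parameter, and $u$ acts on it with degree zero. So its traces at the parameter values $0$ and $1$ agree. By conjugation, $\Tr(u)=\Theta^1(u)$ for all $u\in\cF\cap\Wa\theta$.

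\emph{Step 4: the identity.} It suffices to treat $u\in\Wa\theta$. Let $\lambda$ be an element of the coroot lattice fixed by $\bar u$. Applying Eq.~\eqref{eq:daha} along a reduced word for $t^\lambda$ gives
$$t^\lambda\xi t^{-\lambda}=\xi-\langle\xi,\lambda\rangle+a\sum_{\alpha>0}\langle\xi,\alpha^\vee\rangle\langle\alpha,\lambda\rangle\,\bar s_\alpha.$$
Here $\bar s_\alpha$ is the average of $s_{\alpha,i}$ over $|\langle\alpha,\lambda\rangle|$ consecutive values of $i$. This is a period of $i\mapsto\Theta^1(s_{\alpha,i}u)$, because $t^\lambda$ commutes with $u$. For the same reason,
$$\Tr(t^\lambda\xi t^{-\lambda}u)=\Tr(\xi u).$$
Since $\xi$ is arbitrary, we obtain
$$\Theta^1(u)\,\lambda=a\sum_{\alpha>0}\langle\alpha,\lambda\rangle\,(D_\alpha\Theta^1)(u)\,\alpha^\vee.$$
Apply $\mathrm{pr}$, and view both sides as endomorphisms of the $\bar u$-fixed part of the span of the coroots. This space has dimension $j(u)-j(u_0)$. Taking traces and using Lemma \ref{lem:D}(4) gives the proposition.
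\end{proof}

\subsection{The elliptic part}
Proposition \ref{prop:trace} determines $\hT^1$ from its restriction $\hT^1_{\mathrm{ell}}$ to the elliptic classes:
$$\hT^1=\exp(aD)\,\hT^1_{\mathrm{ell}}.$$
The next statement therefore finishes the proof of Theorem \ref{thm:nabla}.

\begin{proposition}\label{prop:elliptic}
If $a$ is even and $u,u'$ are elliptic, then $\hT_{\varpi^aY_u}(u')\approx\hT_{Y_u}(u')$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:germ} and Proposition \ref{prop:uniform}, the linearly independent elements $\Gamma(Y_u)$ span a $\nabla$-stable subspace of $J$. By Lemma \ref{lem:descent}(1), so do those with $u$ non-elliptic. The matrix of $\nabla^a$ on the quotient is
$$E(u',u)=\hT_{\varpi^aY_u}(u')\big/\hT_{Y_{u'}}(u').$$
Its entries are polynomials in $q$ with rational coefficients, and its denominators are positive constants. It is annihilated by $\prod_{i=0}^{\dim G}(E-q^{ai/2})$. So $E\approx E^1$ with $E^1$ unipotent. We show that $E^1$ is diagonalizable.

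Let $y,y'$ be the fixed points of $u,u'$, and let $\psi$ be an additive character that is trivial on $\varpi k[[\varpi]]$ but not on $k[[\varpi]]$. The integral
$$\int_{\Lambda_\gamma\backslash G(F)}\int_{Y_u+\fg_{y,0+}}\int_{Y_{u'}+\fg_{y',0+}}\psi(\varpi^a\langle\Ad(g)Y,Y'\rangle)\,dY'\,dY\,dg$$
is symmetric in $u$ and $u'$.

Integrate first over $Y'$, then average over $P_{y'}$ and use Eq.~\eqref{eq:KS}. Every $Y\in Y_u+\fg_{y,0+}$ is another possible choice of $Y_u$. So the integral equals
$$\epsilon\,q^{N}\vol(\fg_{y,0+})\vol(\fg_{y',0+})\vol(P_{y'}^+)\,|T_{u'}(k)|\,\Theta_{\varpi^aY_u}(u'),$$
where $P^+_{y'}$ is the pro-unipotent radical and $T_{u'}$ is the torus of type $u'$.

The sign $\epsilon$ is the same for all elliptic types. The volumes of the groups $P_y^+$ differ by powers of $q$. Finally, $|T_{u'}(k)|/(q-1)^{j(u')}\approx d(u')$. So the matrix $\hT_{\varpi^aY_u}(u')$ is symmetric at $q=1$.

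Thus $E^1$ is the product of a positive diagonal matrix and a real symmetric matrix, and is diagonalizable. Being unipotent, it is the identity.
\end{proof}

\section{Explicit computation of Springer characters}\label{sec:main}
\subsection{Unramified elements}\label{sec:unram}
For $w\in W\theta$, a torus of type $w$ is defined over $k$, and its integral elements are power series in $\varpi$ with coefficients in $\ft_w(k)\subset\fg(k)$.

\begin{theorem}\label{thm:unram}
Let $\gamma$ be an integral regular element of a torus of type $w\in W\theta$. Suppose that all $a_\alpha=\val\alpha(\gamma)$ are even. Then $\gamma$ is uniform, and
$$\hT_\gamma\approx d(w)\sum_{v\in W}v\cdot\exp\Bigl(\sum_{\alpha>0}a_\alpha D_\alpha\Bigr)\delta_w.$$
\end{theorem}
\begin{proof}
We use induction on the number of roots. For a torus, this is Eq.~\eqref{eq:depthzero}.

Let $a=\min a_\alpha$. After subtracting a central element, we can write
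$$\gamma=\varpi^a(Y+\gamma'),$$
with $Y\in\ft_w(k)$ noncentral and $\gamma'$ topologically nilpotent. The centralizer $L$ of $Y$ is unramified. The root valuations of $\gamma'$ in $L$ are the numbers $a_\alpha-a$, and these numbers vanish for the roots outside $L$.

By induction and Lemma \ref{lem:descent}(2), the element $Y+\gamma'$ is uniform, and
$$\hT_{Y+\gamma'}\approx d(w)\sum_{v\in W}v\cdot\exp\Bigl(\sum_{\alpha>0}(a_\alpha-a)D_\alpha\Bigr)\delta_w.$$
By Lemma \ref{lem:germ} and Theorem \ref{thm:nabla}, multiplication by $\varpi^a$ preserves uniformity and acts on the value of $\hT$ at $q=1$ by $\exp(aD)$. The operator $D$ commutes with $W$ and, by Lemma \ref{lem:D}(2), with every $D_\alpha$. So the exponentials combine as claimed.
\end{proof}

\subsection{Ramified base change}
We return to the notation of the introduction. By Remark \ref{rmk:bounded}, $\Fl_\gamma$ lies in a Schubert variety that can be bounded uniformly in families with constant root valuations. The fiber and its residue maps depend on finitely many coefficients of $\gamma$. By spreading out, it therefore suffices to treat $\kk=\overline{\mathbb F}_p$, with $\gamma$ defined over a finite field $k$. We enlarge $k$ whenever convenient, and write $\Fr$ for its Frobenius.

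\begin{lemma}\label{lem:lefschetz}
Let $V$ be a variety over $k$, and let $\sigma$ be an automorphism of $V$ over $k$ of order prime to $p$. Suppose that $q$ and the eigenvalues of $\Fr$ on $H^*_c(V)$ generate a torsion-free group. If $|V^{\sigma\Fr^n}|\approx c$, then $c=\chi(V^\sigma)$.
\end{lemma}
The hypothesis on the eigenvalues holds after a finite extension of $k$.
\begin{proof}
We have $|V^{\sigma\Fr^n}|=\sum_\beta c_\beta\beta^n$, where $c_\beta$ is the trace of $\sigma$ on the generalized eigenspace of $\beta$. By assumption there are polynomials $P_1,P_2$ with $P_2(1)\neq0$ and $c=P_1(1)/P_2(1)$ such that
$$P_2(q^n)\sum_\beta c_\beta\beta^n=P_1(q^n)\qquad\text{for }n\equiv1\bmod N.$$
Distinct elements of the group have distinct $N$-th powers. So this identity holds in the group ring, and we may apply the augmentation. This gives $c=\tr(\sigma\mid H_c^*(V))$, which equals $\chi(V^\sigma)$ by \cite[Theorem 3.2]{DL}.
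\end{proof}

Put $m=|W|^2$ and $K'=\kk((\pi))$, where $\pi^m=t$. Let $\sigma(\pi)=\zeta\pi$, where $\zeta\in k$ is a primitive $m$-th root of unity.

Choose $g$ with $\Ad(g)\gamma=\gamma^\flat$ and with entries in $\kk((t^{1/|W|}))$. The element $g\sigma(g)^{-1}$ normalizes $T$. Its image in the affine Weyl group of $K'$ has linear part $w^{\pm1}$, and its translation part lies in $|W|X\subset(1-w)X$. After multiplying $g$ by an element of $T(K')$, we may assume that the translation part is zero. Replacing $w$ by $w^{-1}$ does not change $\Psi_\gamma$, so we ignore this sign. We may also assume that $g$ is defined over $k((\pi))$.

Let $F\subset K'$ be the fixed field of $\phi=\sigma\Fr$. It is a local field with residue field $k$. For $n\equiv1\bmod m$, the fixed field of $\sigma\Fr^n=\phi^n$ is $F_n$.

Over $F$, the element $\gamma$ is \emph{unramified} of type $w$, and its root valuations $a_\alpha=m\nu_\alpha$ are even. Since $w$ is elliptic, $d(w)\delta_w=\sum_\kappa\delta_{\kappa,w}$, where $\kappa$ runs over the characters of $X/(1-w)X$. Theorem \ref{thm:unram} and Lemma \ref{lem:D}(1) show that $\gamma$ is uniform over $F$ and that
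\begin{equation}\label{eq:psi}
\hT_\gamma(w')\approx m^{j(w')}\,\Psi_\gamma(w')\qquad(w'\in W).
\end{equation}
Indeed, the index in Definition \ref{def:psi} is the number of $\kappa$ that are trivial on all the $\alpha_i^\vee$.

\subsection{Proof of Theorem \ref{thm:main}}
Fix $u,y,M,\tau,H$ as in Definition \ref{def:pairing}, and put $j=j(u)$. After conjugating, we may assume that $M$ is a standard Levi subgroup. Let $S$ be its connected center, which is also the connected center of $H$.

Let $P'\subset G(\kk[[\pi]])$ be the standard parahoric subgroup with reductive quotient $M$. Let $Z\subset G(K')/P'$ be the affine Springer fiber of $\gamma$. It carries commuting actions of $\sigma$ and $\Fr$. By Remark \ref{rmk:bounded}, the fixed points of $\sigma$ and of all the $\sigma\Fr^n$ lie in one closed subvariety of finite type, which we may take to be stable under both. We work inside it.

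\subsubsection*{The fixed locus of $\sigma$}
The automorphism $\sigma$ acts linearly on each Bruhat cell of $G(K')/P'$. It follows that its fixed locus is the disjoint union of the $G(K)$-orbits of the points $\pi^\lambda P'$, for $\lambda\in(X/mX)/W_M$.

Put $\tau'=\lambda(\zeta)\in T[m]$. On the orbit of $\pi^\lambda P'$, the automorphism $\sigma$ acts on the tautological $M$-torsor by $\tau'$. The orbit is a partial affine flag variety of $G(K)$. It belongs to a point $y_\lambda$ obtained from $\lambda/m$ by a small generic displacement in the direction $X_*(S)_\R$, and its reductive quotient is $Z_M(\tau')$. (The opposite sign convention for the apartment replaces $\tau'$ by its inverse, which changes nothing below.) The intersection of the orbit with $Z$ is the affine Springer fiber of $\gamma$ at $y_\lambda$.

For a nilpotent $e\in\mathfrak m$ fixed by $\tau'$, let $\epsilon(\tau',e)$ be the Euler characteristic of the locus in this fiber where the residue is $Z_M(\tau')$-conjugate to $e$. It depends only on the $M$-conjugacy class of the pair $(\tau',e)$.

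The coset $\tau S$ contains $m^j$ elements $\tau'$ with $\tau'^m=1$. For each of them, $Z_M(\tau')=H$, and $y_\lambda$ can be chosen in the fixed space of $u$. The construction of the Springer action then gives
$$\tr(u\mid H^*(\Fl_\gamma))=\sum_e\epsilon(\tau',e)\tr(\bar u\mid H^*(\cB_e^H)),$$
where $e$ runs over the nilpotent orbits of $H$. If $e$ is not distinguished, then $H^*(\cB^H_e)$ is induced from a proper parabolic subgroup of $W_H$ \cite{Lu04}. The elliptic element $\bar u$ has trace zero on it. So it suffices to prove, for each distinguished $e$, that
\begin{equation}\label{eq:goal}
\sum_{\substack{\tau'\in\tau S\\\tau'^m=1}}\epsilon(\tau',e)=\frac{m^j}{|W_M|\,|\pi_0Z_H(e)|}\sum_{w'\ \mathrm{elliptic}}\tr(\tau w'\mid H^*(\cB_e^M))\,\Psi_\gamma(w').
\end{equation}

\subsubsection*{The centralizer of $e$}
Let $C$ be a reductive part of $Z_M(e)$ that contains $\tau$. Put $A=\pi_0(C)$, and let $b\in A$ be the class of $\tau$. Since $e$ is distinguished in $H$, the identity component of $C^\tau$ is $S$.

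A semisimple automorphism of a nontrivial semisimple group has fixed points of positive dimension. So $C^\circ$ is a torus, and $\tau$ acts on $C^\circ/S$ with finitely many fixed points. Consequently every element of $\tau C^\circ$ is $C^\circ$-conjugate to an element of $\tau S$.

Let $\Pi\subset C$ be the stabilizer of $\tau S$ under conjugation. The finite group $\Pi/C^\tau$ acts freely on $\tau S$ by translations. The group $\Pi/S$ is the centralizer of $\tau$ in $C/S$. Counting it in two ways gives
\begin{equation}\label{eq:count}
|Z_A(b)|\cdot\det(1-\tau\mid X_*(C^\circ/S))=[\Pi:C^\tau]\cdot|\pi_0Z_H(e)|.
\end{equation}

\subsubsection*{The Lefschetz formula}
Enlarge $k$ so that $e$ is rational, $C^\circ$ is split, and $\Fr$ acts trivially on $A$ and by $q^i$ on $H^{2i}(\cB^M_e)$. The rational classes in the orbit of $e$ are then indexed by the conjugacy classes of $A$. Let $e_b$ represent the class of $b$. Let $\mathcal N$ be the number of $\phi$-fixed points of $Z$ whose residue is conjugate to $e_b$.

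Let $V$ be the natural $A$-torsor over the locus in $Z$ where the residue is geometrically conjugate to $e$. The order of $A$ is prime to $p$. The map $b^{-1}\sigma\Fr$ has $|Z_A(b)|\,\mathcal N$ fixed points on $V$.

The fixed locus of $b^{-1}\sigma$ on $V$ is a $Z_A(b)$-torsor over a part of $Z^\sigma$. This part consists of the points where the class of $\tau'$ in $A$ is conjugate to $b$. Up to $M$-conjugacy, the pairs $(\tau',e)$ that occur are those with $\tau'\in\tau S$ and $\tau'^m=1$, taken modulo $\Pi/C^\tau$. We will see that $\mathcal N$ has a value at $q=1$. After enlarging $k$ once more, Lemma \ref{lem:lefschetz} therefore gives
\begin{equation}\label{eq:N1}
\mathcal N\approx\frac1{[\Pi:C^\tau]}\sum_{\substack{\tau'\in\tau S\\\tau'^m=1}}\epsilon(\tau',e).
\end{equation}

\subsubsection*{The point count}
The element $\gamma$ is elliptic, so it is topologically nilpotent, and it is uniform over $F$. In computing $\mathcal N$, we may thus replace the characteristic function of the class of $e_b$ by its orthogonal projection onto the Green functions of $M$. The orthogonality relations \cite[Theorem 6.9]{DL} give
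$$\mathcal N=\frac1{|W_M|}\sum_{w'\in W_M}\frac{|T_{w'}(k)|}{|Z_M(e_b)(k)|}\,Q_{w'}(e_b)\,\Theta_\gamma(w').$$
In this sum,
\begin{align*}
Q_{w'}(e_b)&\approx\tr(\tau w'\mid H^*(\cB^M_e)),\\
|Z_M(e_b)(k)|/(q-1)^j&\approx|Z_A(b)|\det(1-\tau\mid X_*(C^\circ/S)).
\end{align*}
Moreover, $|T_{w'}(k)|/(q-1)^j\approx d(w')$ if $w'$ is elliptic in $W_M$, and this ratio is $\approx0$ otherwise. Eqs.~\eqref{eq:psi} and \eqref{eq:count} now give
$$\mathcal N\approx\frac{m^j}{|W_M|\,[\Pi:C^\tau]\,|\pi_0Z_H(e)|}\sum_{w'\ \mathrm{elliptic}}\tr(\tau w'\mid H^*(\cB_e^M))\,\Psi_\gamma(w').$$
Comparing with Eq.~\eqref{eq:N1} proves Eq.~\eqref{eq:goal}, and hence Theorem \ref{thm:main}. \qed

\medskip
For $u=1$ we have $M=H=T$ and $\{1,1\}=1$. If $w=s_{\alpha_1}\cdots s_{\alpha_r}$, then $(1-w)X\subset\sum\Z\alpha_i^\vee$. So $\Psi_\gamma(1)$ is the right side of Eq.~\eqref{eq:total}, which is now proved.

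\section{Examples}\label{sec:ex}
\begin{example}
Let $G$ be simple, and let $\gamma$ be homogeneous of slope $d/h$, where $h$ is the Coxeter number and $(d,h)=1$. Then $w$ is a Coxeter element. It has $r!\,h^r/|W|$ shortest factorizations, all of index $1$. Eq.~\eqref{eq:total} gives $d^r$, as in \cite{Fa,So}.
\end{example}

\begin{example}
Let $G=SL_4$ and $\gamma^\flat=t^{6/4}+t^{7/4}$, so that $w$ is a $4$-cycle. View the transpositions as the sides and diagonals of a square. The sides have $\nu=3/2$ and the diagonals have $\nu=7/4$. Of the $16$ shortest factorizations, $4$ use no diagonal and $12$ use one. So
$$\chi(\Fl_\gamma)=\tfrac{24}{6}\Bigl(4\cdot\bigl(\tfrac32\bigr)^3+12\cdot\bigl(\tfrac32\bigr)^2\cdot\tfrac74\Bigr)=243.$$
Theorem \ref{thm:main} gives the following traces on $S_4$.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}\hline
cycle type&$1^4$&$21^2$&$2^2$&$31$&$4$\\\hline
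trace&$243$&$39$&$7$&$6$&$1$\\\hline
\end{tabular}
\end{center}
Their average over $S_4$ is $23$. The numbers $243$ and $23$ are the values at $q=1$ of the Iwahori and spherical point counts found for this element in \cite[\S6]{KT}.
\end{example}

\begin{example}
Let $G=Sp_4$ and let all $\nu_\alpha=1/2$, so that $w=-1$. There are two factorizations of index $1$ and two of index $2$. So $\chi(\Fl_\gamma)=6$ and $\chi(\Fl_\gamma/A_\gamma)=4$.

For $G_2$ and slopes $1/3$ and $1/2$, Eq.~\eqref{eq:stable} gives $4$ and $9$. The numbers $4,4,9$ are the dimensions of the corresponding simple spherical Cherednik modules.
\end{example}

\begin{example}
Let $G=E_8$ and let all $\nu_\alpha=d/2$ with $d$ odd, so that $w=-1$. There are $2025$ sets of eight mutually orthogonal positive roots, each of index $16$. Hence
$$\chi(\Fl_\gamma/A_\gamma)=5\,511\,240\,000\,d^8,\qquad\chi(\Fl_\gamma)=16\,\chi(\Fl_\gamma/A_\gamma).$$
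\end{example}

\section{Applications}\label{sec:app}
\subsection{The stable part}
\begin{proof}[Proof of Eq.~\eqref{eq:stable}]
We have
$$\chi(\Fl_\gamma/A_\gamma)=\frac1{|T^w|}\sum_{\tau\in T^w}\chi(\Fl_\gamma^\tau).$$
An element of finite order prime to $p$ in $G(K)$ is conjugate into $T(\kk)$. So we may assume that $\tau$ is constant. Its centralizer $G^\tau$ is connected, and it is semisimple because $w\in W_\tau$ is elliptic.

The fixed locus of $\tau$ consists of $|W/W_\tau|$ copies of the affine Springer fiber of $\gamma$ for $G^\tau$. Let $X_\tau$ be the coroot lattice of $G^\tau$. Each copy is the disjoint union of $[X:X_\tau]$ affine Springer fibers for the simply connected cover of $G^\tau$, and these are permuted transitively by the centralizer of $\gamma$.

By Eq.~\eqref{eq:total}, $\chi(\Fl_\gamma^\tau)$ is therefore the right side of Eq.~\eqref{eq:total}, with the sum restricted to the tuples for which all $\alpha_i(\tau)=1$. A given tuple occurs for $[X^*(T):\sum\Z\alpha_i]$ elements $\tau$. Finally,
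$$\Bigl[X^*(T):\sum\Z\alpha_i\Bigr]\Bigl[X:\sum\Z\alpha_i^\vee\Bigr]=\det\langle\alpha_i,\alpha_j^\vee\rangle=\det(1-w)=|T^w|.\qedhere$$
\end{proof}

\subsection{Braids}
Let $\kk=\C$, and truncate $\gamma$ so that it converges. Its eigenvalues along a small circle $|t|=\varepsilon$ trace a loop in $\ft^{\mathrm{reg}}/W$. This defines a conjugacy class $\beta_\gamma$ in the braid group of $W$, which for $SL_n$ is the braid of the spectral curve.

Let $\mathcal H$ be the Hecke algebra of $W$, with relations $(T_s-v)(T_s+v^{-1})=0$. The element $T_{\beta_\gamma}$ is the class of the Rouquier complex of $\beta_\gamma$.

\begin{theorem}\label{thm:braid}
With the trace taken in the regular representation,
$$\chi(\Fl_\gamma/A_\gamma)=\lim_{v\to1}\frac{\tr(T_{\beta_\gamma}\mid\mathcal H)}{(v-v^{-1})^r}.$$
\end{theorem}
\begin{proof}
For generic $h$ and $v=e^{\pi ih}$, the regular representation of $\mathcal H$ is the monodromy of the connection
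$$d-h\sum_{\alpha>0}s_\alpha\,d\log\alpha$$
with fiber $\C[W]$; see \cite{BMR}. Along the path $\gamma^\flat(\varepsilon e^{i\vartheta})$, the form $d\log\alpha$ tends uniformly to $i\nu_\alpha\,d\vartheta$ as $\varepsilon\to0$. The trace of the monodromy does not depend on $\varepsilon$. So it equals
$$\tr\Bigl(w^{-1}\exp\Bigl(2\pi ih\sum_{\alpha>0}\nu_\alpha s_\alpha\Bigr)\Bigm|\C[W]\Bigr)=|W|\sum_{l\ge0}\frac{(2\pi ih)^l}{l!}\sum_{s_{\alpha_1}\cdots s_{\alpha_l}=w}\nu_{\alpha_1}\cdots\nu_{\alpha_l}.$$
An elliptic element is not a product of fewer than $r$ reflections. Also $v-v^{-1}\sim2\pi ih$ as $h\to0$. The theorem now follows from Eq.~\eqref{eq:stable}.
\end{proof}

This is the equality predicted in \cite{Tr} once the grading and the $W$-action are forgotten. It confirms, for Euler characteristics, the role proposed in \cite{KT} for Rouquier complexes.

\subsection{Cherednik modules}
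Let $\kk=\C$, and let $\gamma$ be homogeneous and elliptic. We use two known results. By \cite{OY}, the associated graded of the $A_\gamma$-invariant equivariant cohomology for the perverse filtration, with the parameter specialized to $1$, is a finite-dimensional module $L_\gamma$ for the rational Cherednik algebra. Its virtual $W$-character is that of $H^*(\Fl_\gamma)^{A_\gamma}$. By \cite{Yu14}, $H^*(\Fl_\gamma)^{A_\gamma}$ is the summand of $H^*(\Fl_\gamma)$ on which $X$ acts unipotently.

Count odd cohomology negatively, and expand $[L_\gamma]=\sum_\rho m_\rho[\Delta(\rho)]$ in standard modules. The integers $m_\rho$ determine the graded character of $L_\gamma$.

\begin{corollary}\label{cor:cherednik}
The class function $\sum_\rho m_\rho\,\rho$ vanishes on the non-elliptic elements of $W$. Its value at an elliptic element $w'$ is
$$|W|\det(1-w)\sum_{\lambda\in X/(1-w')X}\{t^\lambda w',w\}.$$
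\end{corollary}
\begin{proof}
The graded character of $\Delta(\rho)$ at $w'$ is a power of $z$ times $\rho(w')/\det(1-zw')$. Letting $z\to1$ gives
$$\sum_\rho m_\rho\,\rho(w')=\det(1-w')\tr(w'\mid L_\gamma).$$
This vanishes unless $w'$ is elliptic.

Let $w'$ be elliptic. A generalized eigenspace of $X$ contributes to $\tr(t^\lambda w'\mid H^*(\Fl_\gamma))$ only if its character $\kappa$ is fixed by $w'$. Its contribution is then proportional to $\kappa(\lambda)$. Summing over $\lambda\in X/(1-w')X$ therefore leaves only $\kappa=1$, and the sum is $\det(1-w')\tr(w'\mid L_\gamma)$. Finally, for elliptic $u$, Theorem \ref{thm:main} reads
$$\tr(u\mid H^*(\Fl_\gamma))=|W|\det(1-w)\,\{u,w\}.\qedhere$$
\end{proof}

\end{document}
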